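\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\scal}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Si}{Si}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Embedded eigenvalues for fractional Schr\"odinger operators]{Embedded eigenvalues for fractional and relativistic Schr\"odinger operators with compactly supported potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

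\begin{document}

\begin{abstract}
We study embedded eigenvalues of $\Psi(-\Delta)+V$ on $\R^d$, $d\geq1$, where $\Psi$ is increasing and unbounded. By the theorems of Rellich and Kato, there are none when $\Psi(z)=z$ and $V$ has compact support. We first show that this property characterizes the Laplacian: if $\Psi$ is not affine, then every regular energy is an eigenvalue for some real $V\in C_0^\infty(\R^d)$. In particular, Kato's theorem fails for $(-\Delta)^{\sigma/2}$ with any $\sigma\neq2$, and for $\sqrt{-\Delta+m^2}-m$. We next prove that for $0<\sigma<2$ the potential can be taken attractive and arbitrarily small. Finally, we show that for $m>0$ Kato's theorem does hold, at all energies, for potentials which are small in relativistic units.
\end{abstract}

\maketitle

\section{Introduction}
Let $d\geq1$. We consider on $L^2(\R^d)$ the operator
\begin{align}
H=\Psi(-\Delta)+V, \label{H}
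\end{align}
where $\Psi$ is an increasing function and $V$ is a bounded real potential. The main examples of kinetic energies are
\begin{align}
\Lambda^\sigma:=(-\Delta)^{\sigma/2},\quad \sigma>0,\qquad\text{and}\qquad \sqrt{-\Delta+m^2}-m,\quad m>0. \label{examples}
\end{align}
The first one generates the fractional Schr\"odinger equation \cite{Laskin}, and the second one describes a spinless relativistic particle \cite{Herbst}. For decaying $V$, the essential spectrum of $H$ is a half line, and an eigenvalue in its interior is called embedded. Such an eigenvalue gives a solution of $i\partial_tu=Hu$ whose modulus does not depend on time. It thus rules out local energy decay and global in time Strichartz estimates, even after a cutoff to positive energies.

When $\Psi(z)=z$, the situation is well understood. There are no positive eigenvalues if $V$ has compact support (Rellich \cite{Rellich}, together with unique continuation), or more generally if $V(x)=o(|x|^{-1})$ (Kato \cite{Kato}). We refer to \cite{FroeseHerbst}, \cite{KochTataru} for extensions. The oscillating potential of von Neumann and Wigner \cite{vNW} shows that the rate $|x|^{-1}$ is critical.

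When $\Psi$ is a polynomial of higher degree, this can fail. For even powers of the Laplacian, there are smooth compactly supported potentials with a positive eigenvalue (see \cite{FSWY}).

When $\Psi(-\Delta)$ is nonlocal, much less is known. For short range potentials, the positive eigenvalues form a discrete subset of $(0,\infty)$ (see \cite{BenArtzi}, \cite{ZHZ}). Ishida-L\H{o}rinczi-Sasaki \cite{ILS} excluded them under additional conditions coming from virial, Mourre and Birman-Schwinger arguments. In the opposite direction, L\H{o}rinczi-Sasaki \cite{LS} found relativistic analogues of the von Neumann-Wigner potential, and Cuenin \cite{Cuenin} constructed embedded eigenvalues for a large class of kinetic energies. The potentials in these examples decay slowly, as they must for the Laplacian. To our knowledge, it has remained open whether the analogue of Kato's theorem holds for the nonlocal operators in \eqref{examples}, even for $V\in C_0^\infty(\R^d)$. Accordingly, the absence of embedded eigenvalues is taken as a hypothesis in dispersive estimates such as those of \cite{EGG}.

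The usual proofs of Kato's theorem show that an eigenfunction decays faster than any exponential, and then that it vanishes. The first step is not available when the symbol is not entire. Our aim is to show that this obstruction is real, and to find a regime in which it can be overcome.

We start from the factorization
\begin{align}
-\Delta-k^2=\big(\Psi(-\Delta)-\Psi(k^2)\big)\,Q(-\Delta),\qquad Q(z):=\frac{z-k^2}{\Psi(z)-\Psi(k^2)}. \label{factorization}
\end{align}
Dinh \cite[Subsection 2.3]{Dinh} used it to transfer resolvent estimates from the Laplace-Beltrami operator to its fractional powers, on the way to global Strichartz estimates. In that work $Q$ is a harmless elliptic factor. In the presence of a potential, \eqref{factorization} turns the eigenvalue equation into the Helmholtz equation
\[
(-\Delta-k^2)\phi+VQ(-\Delta)\phi=0,\qquad u=Q(-\Delta)\phi,
\]
and the nonlocality of $Q(-\Delta)$ allows this equation to have compactly supported solutions.

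We use the following assumptions.
\begin{enumerate}
\item The function $\Psi:[0,\infty)\to\R$ satisfies
\begin{align}
\Psi\text{ is continuous and strictly increasing},\qquad \lim_{z\to\infty}\Psi(z)=\infty. \label{assump Psi}
\end{align}
\item The energy $E$ is regular, in the sense that
\begin{align}
E=\Psi(k^2),\quad k>0,\qquad \Psi'(k^2)\text{ exists and belongs to }(0,\infty). \label{assump E}
\end{align}
\end{enumerate}
The operator $H$ is self-adjoint on the domain of $\Psi(-\Delta)$. If $V$ tends to zero at infinity, it is relatively compact, so the essential spectrum of $H$ is $[\Psi(0),\infty)$ and $E$ lies in its interior. For the operators \eqref{examples}, every $E>0$ is regular.

Our first result states that, up to constants, the Laplacian is the only such kinetic energy for which Rellich's theorem holds.

\begin{theorem}\label{theorem general}
Let $d\geq1$ and assume \eqref{assump Psi}, \eqref{assump E}. There exists a real $V\in C_0^\infty(\R^d)$ such that $E$ is an eigenvalue of $\Psi(-\Delta)+V$ if and only if $\Psi$ is not affine. In this case, $V$ can be chosen radial and with the following additional properties.
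\begin{itemize}
\item[1.] If $\Psi(z)/z$ tends to $0$ or to $\infty$ as $z\to\infty$, then $V$ is supported in any prescribed ball centered at the origin.
\item[2.] If $\int_{2k}^\infty(\Psi(\rho^2)-E)^{-1}d\rho=\infty$, then $V\leq0$.
\item[3.] If $d\geq3$, then the multiplicity of $E$ exceeds any prescribed number.
\end{itemize}
\end{theorem}

\begin{coro}\label{coro examples}
Let $d\geq 1$, and let $T$ be either $\Lambda^\sigma$ with $\sigma\in(0,\infty)\backslash\{2\}$, or $\sqrt{-\Delta+m^2}-m$ with $m>0$. For all $E>0$ and $R>0$, there exists a real $V\in C_0^\infty(\{|x|<R\})$ such that $E$ is an eigenvalue of $T+V$.
\end{coro}

As in \cite{vNW}, we choose the eigenfunction first and read off the potential. The eigenfunction is generated by a source which does not radiate, as are the trapped water waves of McIver \cite{McIver}. The link between embedded eigenvalues and a factorization of the dispersion relation is also familiar for periodic operators (see \cite{KV}, \cite{Shipman}). The main difficulty is to keep the zeros of the eigenfunction away from the support of the source. We achieve this by concentrating the source near finitely many spheres.

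These potentials may be large. Our next result shows that this is not necessary for the fractional Laplacian.

\begin{theorem}\label{theorem small}
Let $d\geq1$, $\sigma\in(0,2)$ and $E>0$. There exists $C>0$ such that, for every $R\geq1$, there is a radial $V\in C_0^\infty(\R^d)$ satisfying
\begin{align}
\supp V\subset\{|x|\geq R\},\qquad -C|x|^{-1}\leq V(x)\leq0, \label{small bound}
\end{align}
for which $E$ is an eigenvalue of $\Lambda^\sigma+V$. In particular, $V$ can be taken arbitrarily small in $L^p(\R^d)$ for any $p\in(d,\infty]$.
\end{theorem}

The proof starts from a potential of von Neumann-Wigner type for the Laplacian, built with Pr\"ufer variables in the spirit of \cite{Naboko}. The resolvent of $\Lambda^\sigma$ has a positive tail of polynomial size, and this tail allows us to truncate the potential.

For positive mass the tail is exponentially small, and a version of Kato's theorem survives.

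\begin{theorem}\label{theorem absence}
Let $d\geq1$. There exists $\delta=\delta(d)>0$ with the following property. If $m>0$ and the real measurable function $V$ satisfies
\begin{align}
|V(x)|\leq\delta m\scal{mx}^{-1/2},\qquad \lim_{|x|\to\infty}|x|V(x)=0, \label{assump V}
\end{align}
then $\sqrt{-\Delta+m^2}-m+V$ has no eigenvalue in $(0,\infty)$.
\end{theorem}

\begin{coro}\label{coro light}
Let $m>0$, and let $V$ be bounded and real with $V(x)=o(|x|^{-1})$. There exists $c_0>0$ such that for all $c\geq c_0$, the operator $\sqrt{-c^2\Delta+m^2c^4}-mc^2+V$ has no eigenvalue in $(0,\infty)$.
\end{coro}

The proof of Theorem \ref{theorem absence} combines \eqref{factorization} with the weighted virial identity of Froese-Herbst \cite{FroeseHerbst}. We only use weights whose exponential rate is at most $m/2$.

\begin{rem}
\begin{itemize}
\item[1.] By Corollary \ref{coro examples}, some smallness of $\delta$ is needed in Theorem \ref{theorem absence}. By Theorem \ref{theorem small}, no bound of the form $|V|\leq\delta\scal{x}^{-1/2}$ suffices when the mass is zero.
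\item[2.] In dimension one, the first condition in \eqref{assump V} can be weakened to $|V|\leq\delta m$ (see Remark \ref{rem dimension one}). We do not know whether the exponent $1/2$ is optimal for $d\geq2$.
\item[3.] Our constructions prescribe one energy. We do not address the problem of prescribing several distinct energies with the same potential.
\end{itemize}
\end{rem}

Section 2 collects the facts we need about radial multipliers and fractional resolvents. Section 3 reduces the construction of a potential to that of a suitable source. Theorem \ref{theorem general} is proved in Section 4 and Theorem \ref{theorem small} in Section 5. Section 6 contains the proofs of Theorem \ref{theorem absence} and Corollary \ref{coro light}.

\smallskip
\noindent\textbf{Notation.} We write $r=|x|$, $\scal{x}=(1+|x|^2)^{1/2}$, $B_R=\{|x|<R\}$ and $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)dx$. The norm and inner product of $L^2(\R^d)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. Radial functions are identified with functions of $r$. We fix a radial $\eta\in C_0^\infty(B_1)$ with $\eta\geq0$ and $\int\eta=1$, and set $\eta_\ep=\ep^{-d}\eta(\cdot/\ep)$. In estimates, $c$ and $C$ denote positive constants whose values may vary.

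\section{Functional calculus and resolvent identities}

\subsection{The factorization}
Assume \eqref{assump Psi} and \eqref{assump E}, and set $Q(k^2)=1/\Psi'(k^2)$. Then $Q$ is continuous on $[0,\infty)$ and
\begin{align}
Q>0,\qquad Q(z)=o(z)\quad\text{as }z\to\infty. \label{property Q}
\end{align}
It is constant if and only if $\Psi$ is affine. We also set
\[
M(\rho):=\frac1{\Psi(\rho^2)-E},\qquad \rho\neq k.
\]
This function decreases to zero on $(k,\infty)$ and satisfies
\begin{align}
|M(\rho)|\leq C|\rho-k|^{-1},\qquad 0\leq\rho\leq2k. \label{property M}
\end{align}
Let $q$ be the convolution kernel of $Q(-\Delta)$. It is a real radial tempered distribution.

\begin{lem}\label{lem locality}
Let $R\in(0,\infty]$, and suppose that $q$ vanishes on $B_R\backslash\{0\}$. Then $q=p\delta_0$ in $B_R$ for a constant $p>0$, and $Q(z)$ tends neither to $0$ nor to $\infty$ as $z\to\infty$. If $R=\infty$, then $\Psi$ is affine.
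\end{lem}

\begin{proof}
A radial distribution supported at the origin has the form $p(-\Delta)\delta_0$ with $p$ a polynomial. Testing the equality $q=p(-\Delta)\delta_0$ in $B_R$ against $\eta_\ep*\eta_\ep$, we get for small $\ep$,
\[
\int Q(\ep^{-2}|\xi|^2)\hat\eta(\xi)^2d\xi=\int p(\ep^{-2}|\xi|^2)\hat\eta(\xi)^2d\xi.
\]
By \eqref{property Q}, the left hand side is positive and is $o(\ep^{-2})$. The right hand side is a polynomial in $\ep^{-2}$ of the same degree as $p$. Hence $p$ is a positive constant. If $Q$ tended to $0$ or to $\infty$, so would the left hand side as $\ep\to0$, which is impossible. If $R=\infty$, then $Q=p$.
\end{proof}

\subsection{Radial functions}
Let $J(t):=\sqrt t\,J_{d/2-1}(t)$, where $J_\nu$ is the Bessel function. The function $J$ is bounded and real analytic on $(0,\infty)$. There are real constants $\theta_d,\alpha_d$ such that (see \cite[Section 7.21]{Watson})
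\begin{align}
J(t)=\sqrt{2/\pi}\,\Big(\cos(t-\theta_d)+\frac{\alpha_d}t\sin(t-\theta_d)\Big)+O(t^{-2}),\qquad t\to\infty. \label{bessel}
\end{align}
For a radial function $f$, we write $\tilde f(r):=r^{(d-1)/2}f(r)$. The Fourier transform is then given by the Hankel transform (see \cite[Chapter IV]{SteinWeiss}):
\begin{align}
(2\pi)^{-d/2}\rho^{(d-1)/2}\hat f(\rho)=\Hc\tilde f(\rho):=\int_0^\infty J(\rho r)\tilde f(r)dr. \label{hankel}
\end{align}
The operator $\Hc$ is unitary on $L^2(0,\infty)$ and is its own inverse. We use the same notation for a radial measure $f$ with compact support in $\R^d\backslash\{0\}$. In that case $\tilde f$ is a measure on $(0,\infty)$.

\begin{lem}\label{lem dirichlet}
Let $I\subset(0,\infty)$ be a compact interval. Uniformly in $r,r'\in I$ and $\lambda\geq2k$,
\[
K_\lambda(r,r'):=\int_{2k}^\lambda J(\rho r)J(\rho r')d\rho=\frac{\sin\lambda(r-r')}{\pi(r-r')}+O(1).
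\]
\end{lem}

\begin{proof}
By \eqref{bessel}, the difference $J(\rho r)J(\rho r')-\pi^{-1}\cos\rho(r-r')$ is, up to $O(\rho^{-2})$, a linear combination of
\[
\cos(\rho(r+r')-2\theta_d),\qquad \rho^{-1}\sin(\rho(r+r')-2\theta_d),\qquad\rho^{-1}\sin\rho(r-r').
\]
The coefficients are bounded and do not depend on $\rho$. The integrals of these three functions over $[2k,\lambda]$ are uniformly bounded. So is the term $\sin(2k(r-r'))/(r-r')$ coming from the lower limit in the main integral.
\end{proof}

\subsection{Fractional and relativistic resolvents}
For $t>0$, let $Y_t(x)=t^{d/2-1}Y_1(\sqrt tx)$ be the kernel of $(-\Delta+t)^{-1}$. Recall that $Y_1$ is positive and continuous away from the origin, that $\int Y_1=1$, and that $e^{|x|/2}Y_1$ is integrable. The next decomposition is a form of the classical resolvent formula for fractional powers (see \cite{KatoFrac} and also \cite{Kwasnicki}).

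\begin{prop}\label{prop fractional}
Let $\Psi(z)=z^s$ with $s=\sigma/2\in(0,1)$, and let $\gamma=k^{2-2s}/s$. There exists a positive radial $G\in L^1(\R^d)$ such that
\begin{align}
Q(-\Delta)\phi=\gamma\phi+G*(-\Delta-k^2)\phi,\qquad\phi\in C_0^\infty(\R^d), \label{decomposition}
\end{align}
and
\begin{align}
G(x)\geq c|x|^{-d-\sigma},\qquad|x|\geq1. \label{tail}
\end{align}
\end{prop}

\begin{proof}
Since $s<1$, the function $F(z)=(z^s-E)^{-1}-\gamma(z-k^2)^{-1}$ is holomorphic in $\C\backslash(-\infty,0]$. It is bounded near $0$ and is $O(|z|^{-s})$ at infinity. The Cauchy formula gives
\[
F(z)=\int_0^\infty\frac{n(t)}{z+t}dt,\qquad n(t)=-\frac1\pi\im F(-t+i0)=\frac{t^s\sin\pi s}{\pi|t^se^{i\pi s}-E|^2}.
\]
The density $n(t)$ is comparable to $\min(t^s,t^{-s})$. Hence $G:=\int_0^\infty Y_t\,n(t)dt$ is positive and integrable, and $\hat G(\xi)=F(|\xi|^2)$. As $Q(z)=\gamma+(z-k^2)F(z)$, we obtain \eqref{decomposition}. Keeping only $|x|^{-2}\leq t\leq2|x|^{-2}$ in the definition of $G$ gives \eqref{tail}.
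\end{proof}

\begin{prop}\label{prop relativistic}
For $\omega\geq1$, let $G_\omega=(\sqrt{-\Delta+1}+\omega)^{-1}$. There exists $C_1=C_1(d)$ such that for every real function $\varphi$ with Lipschitz constant at most $1/2$,
\[
\|e^\varphi G_\omega f\|\leq C_1\|e^\varphi f\|.
\]
\end{prop}

\begin{proof}
We use the identity
\[
\frac1{\sqrt z+\omega}=\frac1\pi\int_0^\infty\frac{\sqrt t}{t+\omega^2}\frac{dt}{z+t},\qquad z>0.
\]
It shows that the kernel of $G_\omega$ is $\pi^{-1}\int_0^\infty\sqrt t\,(t+\omega^2)^{-1}Y_{1+t}\,dt$. By scaling, $\int e^{|x|/2}Y_{1+t}\,dx\leq C(1+t)^{-1}$. The integral of this kernel against $e^{|x|/2}$ is thus at most $C\int_0^\infty\sqrt t\,(1+t)^{-2}dt$. Since $e^{\varphi(x)-\varphi(y)}\leq e^{|x-y|/2}$, the Young inequality gives the result.
\end{proof}

\section{Reduction of the problem}
Assume \eqref{assump Psi} and \eqref{assump E}. An \textbf{admissible source} is a nonzero real radial finite measure $g$, compactly supported in $\R^d\backslash\{0\}$, whose Fourier transform vanishes on $\{|\xi|=k\}$. By \eqref{hankel}, the last condition reads
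\begin{align}
\int J(kr)\,\tilde g(dr)=0. \label{no radiation}
\end{align}
By \eqref{property M}, the function $M(|\xi|)\hat g(\xi)$ is then bounded. We denote its inverse Fourier transform by $u_g$. This is a real radial tempered distribution. If $g=(-\Delta-k^2)\phi$ with $\phi\in C_0^\infty(\R^d)$, then \eqref{factorization} gives
\begin{align}
u_g=Q(-\Delta)\phi. \label{u from phi}
\end{align}

\begin{prop}\label{prop reduction}
Let $g$ be an admissible source. Suppose that $u_g$ is continuous and nowhere zero on an open neighborhood $U$ of $\supp g$. Then there is a real radial $V\in C_0^\infty(U\backslash\{0\})$ such that $E$ is an eigenvalue of $\Psi(-\Delta)+V$, with a radial eigenfunction. Moreover:
\begin{itemize}
\item[1.] if $g$ is smooth, one can take $V=-g/u_g$;
\item[2.] if $g$ is a function and $gu_g\geq0$, one can take $V\leq0$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose first that $g$ is smooth. Then $\hat u_g$ is bounded and rapidly decreasing, so $u_g$ is smooth and belongs to $L^2$. Moreover $\Psi(|\xi|^2)\hat u_g=E\hat u_g+\hat g\in L^2$. Hence $u_g$ lies in the domain of $\Psi(-\Delta)$ and
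\[
(\Psi(-\Delta)-E)u_g=g.
\]
Set $V=-g/u_g$ on $\{u_g\neq0\}$ and $V=0$ outside $\supp g$. These two open sets cover $\R^d$, and the definitions agree on their intersection. Thus $V$ is smooth and $(\Psi(-\Delta)+V)u_g=Eu_g$.

In general, let $2\ep$ be smaller than the distance from $\supp g$ to the complement of $U\backslash\{0\}$. The source $g_\ep=\eta_\ep*g$ is admissible and smooth, and $u_{g_\ep}=\eta_\ep*u_g$. If $x\in\supp g_\ep$, then $u_g$ has a constant strict sign on the closed ball of radius $\ep$ centered at $x$. Hence $u_{g_\ep}(x)$ has this sign too, and the first case applies to $g_\ep$. If $gu_g\geq0$, the same observation gives $g_\ep u_{g_\ep}\geq0$, so $V\leq0$.
\end{proof}

\section{Embedded eigenvalues for general kinetic energies}
In this section we assume \eqref{assump Psi} and \eqref{assump E}. We construct a source satisfying the hypothesis of Proposition \ref{prop reduction}. The construction depends on the integrability of $M$ at infinity.

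\subsection{The non-integrable case}
In this case, the field on a thin shell is dominated by the contribution of that shell.

\begin{prop}\label{prop divergent}
Suppose that $\int_{2k}^\infty M(\rho)d\rho=\infty$, and let $R_0>0$. There exists a bounded admissible source $g$, supported in $B_{R_0}$, such that $u_g$ is continuous on $\R^d\backslash\{0\}$, has no zero on $\supp g$, and satisfies $gu_g\geq0$.
\end{prop}

\begin{proof}
Fix $0<a_1<a_2<R_0$ with $J(ka_1)J(ka_2)\neq0$. For small $\ep>0$, let $I_j=[a_j,a_j+\ep]$ and define $g$ by
\[
\tilde g=\kappa_1\one_{I_1}+\kappa_2\one_{I_2},\qquad\kappa_1=\frac1\ep\int_{I_2}J(kr)dr,\quad\kappa_2=-\frac1\ep\int_{I_1}J(kr)dr.
\]
Then \eqref{no radiation} holds, and $\kappa_1,\kappa_2$ have nonzero limits as $\ep\to0$. The constants below do not depend on $\ep$.

Since $M$ is continuous and decreases to zero on $[2k,\infty)$, there is a finite positive measure $\mu$ on $(2k,\infty)$ such that $M(\rho)=\mu((\rho,\infty))$ for $\rho\geq2k$. We thus have in $L^2(0,\infty)$,
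\begin{align}
\tilde u_g(r)=\int_0^{2k}M(\rho)J(\rho r)\Hc\tilde g(\rho)d\rho+\sum_{j=1}^2\kappa_j\int D_j(\lambda,r)d\mu(\lambda), \label{splitting}
\end{align}
where $D_j(\lambda,r)=\int_{I_j}K_\lambda(r,r')dr'$.

By \eqref{no radiation}, we have $|\Hc\tilde g(\rho)|\leq C\ep|\rho-k|$ for $0<\rho\leq2k$. In view of \eqref{property M}, the first term in \eqref{splitting} is continuous in $r$ and is $O(\ep)$.

Let $\Si(t)=\int_0^t\tau^{-1}\sin\tau\,d\tau$. Lemma \ref{lem dirichlet} gives, locally uniformly in $r>0$ and uniformly in $\lambda$,
\[
D_j(\lambda,r)=\frac1\pi\Big(\Si(\lambda(a_j+\ep-r))+\Si(\lambda(r-a_j))\Big)+O(\ep).
\]
In particular $D_j$ is bounded in the same sense. By dominated convergence, $\tilde u_g$ is continuous on $(0,\infty)$.

Now let $r\in I_j$. Both arguments of $\Si$ are nonnegative, and one of them is at least $\lambda\ep/2$. Since $\Si(t)\geq c\min(1,t)$ for $t\geq0$, we get
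\[
D_j(\lambda,r)\geq c\min(1,\lambda\ep)-C\ep.
\]
For $i\neq j$, Lemma \ref{lem dirichlet} gives $D_i(\lambda,r)=O(\ep)$, because $I_1$ and $I_2$ stay a fixed distance apart. Finally, the Fubini theorem gives
\[
\int\min(1,\lambda\ep)d\mu(\lambda)=\ep\int_0^{1/\ep}\mu((\rho,\infty))d\rho\geq\ep\int_{2k}^{1/\ep}M(\rho)d\rho.
\]
Inserting these bounds in \eqref{splitting}, we obtain
\[
\kappa_j^{-1}\tilde u_g(r)\geq\ep\Big(c\int_{2k}^{1/\ep}M(\rho)d\rho-C\Big),\qquad r\in I_j.
\]
The right hand side is positive for small $\ep$.
\end{proof}

\subsection{The integrable case}
This case includes the Laplacian, so we have to use the nonlocality of $Q(-\Delta)$. The next lemma provides an annulus on which the fields of the admissible sources it contains have no common zero. Positivity of $Q$ takes care of the interior of the annulus. Nonlocality is only needed on the outer sphere.

\begin{lem}\label{lem annulus}
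Let $R_0\in(0,\infty]$, and suppose that $q$ does not vanish identically on $B_{R_0}\backslash\{0\}$. There exist $0<a<R<R_0$ with the following property. For every $r\in[a,R]$, there is a smooth admissible source $g$, supported in $\{a\leq|x|\leq R\}$, such that $u_g(r)\neq0$.
\end{lem}

\begin{proof}
All our sources have the form $g=(-\Delta-k^2)\phi$, with $\phi\in C_0^\infty(\R^d)$ real and radial. Thus $\hat g$ vanishes on $\{|\xi|=k\}$, and $u_g=q*\phi$ by \eqref{u from phi}.

\emph{The outer sphere.} Choose $\psi\in C_0^\infty(B_{R_0}\backslash\{0\})$ with $\scal{q,\psi}\neq0$. Choose also a real radial $\eta^1\in C_0^\infty(B_1\backslash\{0\})$ of integral one, and put $\phi_1=\ep^{-d}\eta^1(\cdot/\ep)$. As $\ep\to0$, $q*\phi_1$ converges to $q$ in the sense of distributions. For small $\ep$, the function $q*\phi_1$ is therefore nonzero at some point of $\supp\psi$, and this point lies outside $\overline{B_\ep}$. Let $R$ be its modulus. Then $R<R_0$, $\phi_1\in C_0^\infty(B_R\backslash\{0\})$ and $(q*\phi_1)(R)\neq0$.

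\emph{The inner sphere.} We claim that there is a real radial $\phi_0\in C_0^\infty(B_R)$ such that
\[
(-\Delta-k^2)\phi_0=0\text{ near the origin},\qquad(q*\phi_0)(0)\neq0.
\]
If $q$ does not vanish identically on $B_R\backslash\{0\}$, we can take $\phi_0$ supported in this set, since $q$ is real and radial. Otherwise $q=p\delta_0$ in $B_R$ with $p>0$, by Lemma \ref{lem locality}. We then take for $\phi_0$ a cutoff of the regular radial solution of the Helmholtz equation which equals one at the origin. This proves the claim.

We now fix $a\in(0,R)$ so small that $(q*\phi_0)(a)\neq0$ and that $(-\Delta-k^2)\phi_j=0$ on $B_a$ for $j=0,1$. This settles the cases $r=a$ and $r=R$.

\emph{The interior.} Let $a<r<R$, and let $\nu_r$ be the uniform probability measure on $\{|x|=r\}$. For small $\ep$, the function $\phi=\eta_\ep*\eta_\ep*\nu_r$ is supported in the open annulus. Since $q*\phi$ is radial and $Q>0$,
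\[
(q*\phi)(r)=\int q*\phi\,d\nu_r=\big(Q(-\Delta)(\eta_\ep*\nu_r),\eta_\ep*\nu_r\big)>0.\qedhere
\]
\end{proof}

\begin{prop}\label{prop convergent}
Suppose that $\int_{2k}^\infty M(\rho)d\rho<\infty$, and let $R_0$ be as in Lemma \ref{lem annulus}. There exists an admissible source $g$, carried by finitely many spheres in $B_{R_0}$, such that $u_g$ is continuous on $\R^d\backslash\{0\}$ and has no zero on $\supp g$.
\end{prop}

\begin{proof}
For $r,r'>0$, we define
\[
\Kc(r,r'):=\int_0^\infty M(\rho)J(\rho r)\big(J(\rho r')-\one_{\{\rho<2k\}}J(kr')\big)d\rho.
\]
By \eqref{property M} and the boundedness of $J$, this integral converges absolutely and $\Kc$ is continuous. Let $g$ be an admissible source. By \eqref{hankel}, \eqref{no radiation} and the Fubini theorem, $u_g$ coincides away from the origin with the continuous function given by
\begin{align}
\tilde u_g(r)=\int\Kc(r,r')\,\tilde g(dr'). \label{kernel formula}
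\end{align}

Let $I=[a,R]$ be given by Lemma \ref{lem annulus}, and let $r\in I$. The function $\Kc(r,\cdot)$ is not a multiple of $J(k\cdot)$ on $I$. Otherwise \eqref{no radiation} and \eqref{kernel formula} would give $u_g(r)=0$ for every admissible source supported in the annulus. Since $J(k\cdot)$ is not identically zero on $I$, there are $r',r''\in I$ such that
\begin{align}
\Kc(r,r')J(kr'')-\Kc(r,r'')J(kr')\neq0. \label{minor}
\end{align}
For fixed $r',r''$, this is an open condition on $r$. By compactness, there is a finite set $S\subset I$ such that for every $r\in I$, \eqref{minor} holds with some $r',r''\in S$. This applies in particular to every $r\in S$.

Consider the real vector space
\[
X:=\Big\{(\kappa_{r'})_{r'\in S}\ :\ \sum_{r'\in S}\kappa_{r'}J(kr')=0\Big\}
\]
and the linear forms $\ell_r(\kappa)=\sum_{r'\in S}\Kc(r,r')\kappa_{r'}$, $r\in S$. By \eqref{minor}, none of these forms vanishes identically on $X$. A real vector space is not a finite union of proper subspaces, so there is $\kappa\in X$ with $\ell_r(\kappa)\neq0$ for all $r\in S$. The source defined by $\tilde g=\sum_{r'\in S}\kappa_{r'}\delta_{r'}$ is admissible, and $\tilde u_g(r)=\ell_r(\kappa)\neq0$ for $r\in S$.
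\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem \ref{theorem general}]
If $\Psi$ is affine, the theorems of Rellich and Kato exclude the eigenvalue $E$. Suppose that $\Psi$ is not affine. If $M$ is not integrable at infinity, Propositions \ref{prop divergent} and \ref{prop reduction} give a potential satisfying Items 1 and 2.

Suppose that $M$ is integrable at infinity. By Lemma \ref{lem locality}, the hypothesis of Lemma \ref{lem annulus} holds with $R_0=\infty$. If $\Psi(z)/z$ tends to $0$ or to $\infty$, then $Q(z)$ tends to $\infty$ or to $0$, and the hypothesis holds for every $R_0>0$. Propositions \ref{prop convergent} and \ref{prop reduction} then give the potential, together with Item 1.

For Item 3, we perform the construction in dimension $d+2l$. We obtain a potential $V(r)$ supported in an annulus, and a radial eigenfunction $u(r)$. Let $P$ be a homogeneous harmonic polynomial of degree $l$ on $\R^d$. By Bochner's identity \cite[Chapter IV]{SteinWeiss}, the Fourier transform of $P(x)u(|x|)$ on $\R^d$ is a constant multiple of $P(\xi)\hat u(|\xi|)$, where $\hat u$ is computed in $\R^{d+2l}$. The same holds for $Vu$, with the same constant. Hence $P(x)u(|x|)$ is an eigenfunction of $\Psi(-\Delta)+V(|x|)$ on $\R^d$ with eigenvalue $E$. For $d\geq3$, the dimension of the space of such polynomials tends to infinity with $l$.
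\end{proof}

Corollary \ref{coro examples} follows from Item 1.

\section{Embedded eigenvalues for small potentials}
In this section $\Psi(z)=z^{\sigma/2}$ with $0<\sigma<2$, and $E=k^\sigma$.

\subsection{A decaying solution of the Helmholtz equation}
We need a potential of von Neumann-Wigner type which acts only where the solution is positive.

\begin{lem}\label{lem prufer}
There exist $A>0$ and $\ep>0$, depending only on $d$ and $k$, with $k\ep<1$ and the following property. For every $R\geq1$, there are smooth real radial functions $v,W$ on $\R^d$ such that
\begin{align}
(-\Delta-k^2)v=Wv \label{local equation}
\end{align}
and:
\begin{itemize}
\item[1.] $W\not\equiv0$, $W=0$ on $B_R$, $0\leq W\leq A/r$, and $v>0$ on $\supp W$;
\item[2.] $|v(r)|+|v'(r)|\leq C_Rr^{-d-4}$ for $r\geq R$;
\item[3.] there are arbitrarily large $L$ such that $v(L)=0$, $v'(L)>0$ and $W(r)=0$ for $|r-L|\leq4\ep$.
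\end{itemize}
\end{lem}

\begin{proof}
Let $\chi$ be a nonzero smooth $2\pi$-periodic function with $0\leq\chi\leq1$, supported in $[\pi/8,3\pi/8]+2\pi\Z$. The mean value $\bar F$ of $F(\theta)=\chi(\theta)\sin2\theta$ is positive. We set
\[
A=\frac{2k(d+4)}{\bar F},\qquad\ep=\frac\pi{64k}.
\]
Let $\zeta\in C^\infty(\R,[0,1])$ vanish on $(-\infty,1]$ and equal one on $[2,\infty)$.

On $B_R$, let $v$ be the regular radial solution of $(-\Delta-k^2)v=0$ with $v(0)=1$. For $r>0$, the equation \eqref{local equation} reads
\[
\tilde v''=-(k^2+U)\tilde v,\qquad U=W-\frac{(d-1)(d-3)}{4r^2}.
\]
In the Pr\"ufer variables $\tilde v=\varrho\sin\theta$, $\tilde v'=k\varrho\cos\theta$, with $\varrho>0$, it becomes
\begin{align}
\theta'=k+\frac Uk\sin^2\theta,\qquad(\log\varrho)'=-\frac U{2k}\sin2\theta. \label{prufer}
\end{align}
We continue $v$ to $r\geq R$ by solving \eqref{prufer} with
\[
W(r):=\frac Ar\,\zeta(r/R)\,\chi(\theta(r)).
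\]
The equation for $\theta$ is closed, with a smooth bounded right hand side. The solution is thus global and smooth, and $\theta'=k+O(1/r)$. Item 1 follows from the choice of $\supp\chi$.

Let $\Phi$ be a periodic primitive of $F-\bar F$. Then $F(\theta)-\bar F=k^{-1}(\Phi(\theta))'+O(1/r)$. An integration by parts shows that $\int_{2R}^r(F(\theta(t))-\bar F)t^{-1}dt$ is bounded. Hence
\[
\log\varrho(r)=-\frac{A\bar F}{2k}\log r+O(1)=-(d+4)\log r+O(1),
\]
which gives Item 2.

Finally, take $L$ large with $\theta(L)\in2\pi\Z$. Then $v(L)=0$ and $v'(L)>0$. As $0<\theta'\leq2k$ for large $r$, we have $|\theta(r)-\theta(L)|\leq\pi/8$ for $|r-L|\leq4\ep$. This gives Item 3.
\end{proof}

\subsection{Truncation}
\begin{proof}[Proof of Theorem \ref{theorem small}]
Fix $R\geq1$, and let $v,W,L,\ep$ be as in Lemma \ref{lem prufer}. The constants below may depend on $R$ but not on $L$. Since $v(L)=0$,
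\begin{align}
(-\Delta-k^2)(\one_{B_L}v)=\one_{B_L}Wv+v'(L)\,dS_L, \label{truncated}
\end{align}
where $dS_L$ is the surface measure on $\{|x|=L\}$.

We smooth out the last term. Let $\tau=\int\eta_\ep(x)\cos(kx_1)dx$, which is positive because $k\ep<1$. By the mean value property for the Helmholtz equation, $(\eta_\ep*f)(x)=\tau f(x)$ whenever $(-\Delta-k^2)f=0$ in the ball of radius $\ep$ centered at $x$. Therefore the formulas
\[
\phi=v\ \text{ for }r<L-2\ep,\qquad\phi=\tau^{-1}\eta_\ep*(\one_{B_L}v)\ \text{ for }r>L-3\ep
\]
agree on the overlap, and define a real radial $\phi\in C_0^\infty(\R^d)$. By \eqref{truncated},
\[
g:=(-\Delta-k^2)\phi=g_1+g_2,\qquad g_1=\one_{B_L}Wv,\quad g_2=\tau^{-1}v'(L)\,\eta_\ep*dS_L.
\]
Both terms are smooth and nonnegative. They are supported in $\{R\leq r\leq L-4\ep\}$ and in $\{|r-L|\leq\ep\}$ respectively. Thus $g$ is an admissible source, and \eqref{u from phi} and \eqref{decomposition} give
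\[
u_g=\gamma\phi+G*g,\qquad G*g\geq0.
\]

On $\supp g_1$ we have $u_g\geq\gamma v>0$, and so
\[
0\leq\frac g{u_g}\leq\frac W\gamma\leq\frac A{\gamma r}.
\]

On $\supp g_2$, Item 2 of Lemma \ref{lem prufer} gives $|\phi|+g_2\leq CL^{-d-4}$. On the other hand, there is a ball independent of $L$ on which $Wv$ has a positive integral. By \eqref{tail}, we have $G*g\geq cL^{-d-\sigma}$ on $\supp g_2$ for large $L$. Since $\sigma<2$, it follows that for large $L$, on $\supp g_2$,
\[
u_g\geq\frac c2L^{-d-\sigma}>0,\qquad0\leq\frac g{u_g}\leq CL^{\sigma-4}\leq\frac A{\gamma r}.
\]

By Proposition \ref{prop reduction}, $E$ is an eigenvalue of $\Lambda^\sigma+V$ with $V=-g/u_g$. This potential satisfies \eqref{small bound} with the constant $A/\gamma$, which does not depend on $R$.
\end{proof}

\section{Absence of embedded eigenvalues}

\subsection{Weighted estimates}
Let $\beta\geq0$ be a smooth radial function on $\R^d$. We set $b=r\beta$ and $\varphi(r)=\int_0^rb(t)dt$, so that $\nabla\varphi=\beta x$. With the skew-symmetric operator $D=x\cdot\nabla+d/2$, we have
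\[
P_\varphi:=e^\varphi(-\Delta-k^2)e^{-\varphi}=-\Delta-k^2-b^2+2\beta D+r\partial_r\beta.
\]
The following identities are those of \cite{FroeseHerbst}.

\begin{lem}\label{lem virial}
For compactly supported $w\in H^2(\R^d)$ and $\vartheta\in\R$,
\begin{align}
\re(P_\varphi w,w)&=\|\nabla w\|^2-\int(k^2+b^2)|w|^2dx, \label{energy}\\
\re(P_\varphi w,(D-\vartheta)w)&=(1-\vartheta)\|\nabla w\|^2+2\|\beta^{1/2}Dw\|^2+\int\Theta_\vartheta|w|^2dx, \label{virial}
\end{align}
where $\Theta_\vartheta=\vartheta(k^2+b^2)+rbb'-\frac12(r\partial_r)^2\beta$.
\end{lem}

\begin{proof}
The operator $2\beta D+r\partial_r\beta$ is skew-symmetric, which gives \eqref{energy}. Integrating by parts, we have for any smooth real function $h$,
\[
\re(-\Delta w,Dw)=\|\nabla w\|^2,\qquad\re(hw,Dw)=-\frac12\int(x\cdot\nabla h)|w|^2dx.
\]
Taking $h=-k^2-b^2+r\partial_r\beta$ gives \eqref{virial} for $\vartheta=0$. The general case follows from \eqref{energy}.
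\end{proof}

We now choose the weights. Given $k>0$, fix $\zeta\in C_0^\infty([0,\infty),[0,1])$, equal to one near zero, such that $|t\zeta'(t)|\leq k^2$. A slowly varying function of $\log t$ has these properties. For $0\leq\ep\leq1$, let
\[
\beta_\ep(r):=\frac{\zeta(\ep r)}{2\sqrt{r^2+16}},
\]
and let $b_\ep,\varphi_\ep$ be the associated functions. Then $0\leq b_\ep\leq1/2$ and $0\leq\varphi_\ep\leq\varphi_0$. For $\ep>0$, the weight $\varphi_\ep$ is constant near infinity, and it converges pointwise to $\varphi_0$ as $\ep\to0$. Note that $\varphi_0$ does not depend on $k$.

\begin{prop}\label{prop carleman}
Let $w\in H^1(\R^d)\cap H^2_{\mathrm{loc}}(\R^d)$.
\begin{itemize}
\item[1.] There exist $C,R_1>0$, independent of $w$ and of $\ep\in(0,1]$, such that
\begin{align}
\|w\|_{H^1}\leq C\|\scal{x}P_{\varphi_\ep}w\|+C\|w\|_{L^2(B_{R_1})}. \label{estimate infinity}
\end{align}
\item[2.] There exists $C_2=C_2(d)$, independent of $k$, such that
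\begin{align}
\sqrt{1+k^2}\,\|w\|\leq C_2\|\scal{x}^{1/2}P_{\varphi_0}w\|. \label{carleman}
\end{align}
\end{itemize}
\end{prop}

\begin{proof}
Let $\chi\in C_0^\infty(\R^d)$ equal one near the origin. Since $w\in H^1$ and $b_\ep$ is bounded, $\scal{x}[P_{\varphi_\ep},\chi(\cdot/n)]w$ tends to zero in $L^2$ as $n\to\infty$. We may thus assume that $w$ has compact support.

1. Let $f=P_{\varphi_\ep}w$. As $b_0'\geq0$ and $b_0\leq1/2$, we have $rb_\ep b_\ep'\geq-k^2/4$. Moreover $|(r\partial_r)^2\beta_\ep|\leq C\scal{r}^{-1}$ uniformly in $\ep$. Hence $\Theta_1\geq-C$ everywhere, and $\Theta_1\geq k^2/2$ outside a fixed ball $B_{R_1}$. The identity \eqref{virial} with $\vartheta=1$ gives
\[
\frac{k^2}2\|w\|^2\leq C\|\scal{x}f\|\,\|w\|_{H^1}+C\|w\|^2_{L^2(B_{R_1})}.
\]
By \eqref{energy}, $\|w\|_{H^1}\leq C(\|w\|+\|f\|)$. These two bounds imply \eqref{estimate infinity}.

2. Let $f=P_{\varphi_0}w$ and $\lambda=\sqrt{r^2+16}$. We compute
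\[
(r\partial_r)^2\beta_0=-\frac{r^2}{\lambda^3}+\frac{3r^4}{2\lambda^5}\leq\frac{r^2}{2\lambda^3}=\frac{2b_0^2}\lambda\leq\frac{b_0^2}2.
\]
Thus $\Theta_{1/2}\geq k^2/2+b_0^2/4$. We use \eqref{virial} with $\vartheta=1/2$, together with
\[
|(f,Dw)|\leq2\|\beta_0^{1/2}Dw\|^2+\tfrac18\|\beta_0^{-1/2}f\|^2.
\]
This gives
\[
\frac12\|\nabla w\|^2+\frac{k^2}2\|w\|^2+\frac14\|b_0w\|^2\leq\frac18\|\beta_0^{-1/2}f\|^2+\frac12\|f\|\,\|w\|.
\]
The function $b_0$ is bounded from below by a positive constant outside $B_1$. The Poincar\'e inequality on $B_2$, applied to a cutoff of $w$, then gives $\|w\|^2\leq C(\|\nabla w\|^2+\|b_0w\|^2)$. Hence the left hand side above is at least $c(1+k^2)\|w\|^2$ with $c=c(d)$. Since $\beta_0^{-1}\leq8\scal{x}$, we obtain \eqref{carleman}.
\end{proof}

\subsection{Relativistic operators}
\begin{proof}[Proof of Theorem \ref{theorem absence}]
By scaling, we may assume that $m=1$. Let $u\in H^1(\R^d)$ satisfy
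\[
(\sqrt{-\Delta+1}-\omega)u=-Vu,\qquad\omega=1+E>1,
\]
and define $k>0$ by $\omega^2=1+k^2$. The factorization \eqref{factorization} now reads
\[
-\Delta-k^2=(\sqrt{-\Delta+1}-\omega)(\sqrt{-\Delta+1}+\omega).
\]
Hence the function $v:=2\omega G_\om u$, where $G_\om$ is the operator of Proposition \ref{prop relativistic}, belongs to $H^2$ and satisfies
\begin{align}
(-\Delta-k^2)v=-2\omega Vu,\qquad u=v-G_\om Vu. \label{system}
\end{align}
We assume that $\delta C_1\leq1/2$. Let $\varphi$ be a weight with Lipschitz constant at most $1/2$ such that $e^\varphi u\in L^2$. Then Proposition \ref{prop relativistic} and the second equation in \eqref{system} give
\begin{align}
\|e^\varphi u\|\leq2\|e^\varphi v\|. \label{u by v}
\end{align}

\emph{Exponential decay.} For $\ep>0$, the weight $\varphi_\ep$ is bounded, so \eqref{u by v} applies. Let $w_\ep=e^{\varphi_\ep}v$. By \eqref{system}, we have $P_{\varphi_\ep}w_\ep=-2\omega Ve^{\varphi_\ep}u$. Therefore, for any $R>0$,
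\[
\|\scal{x}P_{\varphi_\ep}w_\ep\|\leq C_R+4\omega\Big(\sup_{|x|\geq R}\scal{x}|V(x)|\Big)\|w_\ep\|.
\]
Here $C_R$ does not depend on $\ep$, because $\varphi_\ep\leq\varphi_0$. For the same reason, $\|w_\ep\|_{L^2(B_{R_1})}$ is uniformly bounded. By the second condition in \eqref{assump V}, we can choose $R$ so large that the last term above is absorbed in \eqref{estimate infinity}. It follows that $w_\ep$ is bounded in $H^1$. Letting $\ep\to0$, we find that $w:=e^{\varphi_0}v\in H^1$ and, by \eqref{u by v}, that $e^{\varphi_0}u\in L^2$.

\emph{Vanishing.} We use in turn \eqref{carleman}, \eqref{system}, the first condition in \eqref{assump V}, and \eqref{u by v}:
\[
\omega\|w\|\leq2C_2\omega\|\scal{x}^{1/2}Ve^{\varphi_0}u\|\leq2C_2\omega\delta\|e^{\varphi_0}u\|\leq4C_2\omega\delta\|w\|.
\]
If $4C_2\delta<1$, then $w=0$, and $u=0$ by \eqref{u by v}. Both conditions imposed on $\delta$ depend only on $d$.
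\end{proof}

\begin{rem}\label{rem dimension one}
The proof of exponential decay only uses $|V|\leq\delta$ and $|x|V(x)\to0$. If $d=1$, we can conclude with the linear weight $x/2$. Indeed, $|(\xi+i/2)^2-k^2|\geq\omega/4$ for all real $\xi$. By \eqref{system} and \eqref{u by v}, the function $w=e^{x/2}v$ thus satisfies $\omega\|w\|/4\leq4\omega\delta\|w\|$, and it vanishes for small $\delta$.
\end{rem}

\begin{proof}[Proof of Corollary \ref{coro light}]
The operator is $c$ times $\sqrt{-\Delta+(mc)^2}-mc+V/c$. By assumption $|V(x)|\leq C\scal{mx}^{-1/2}$, so for $c\geq1$,
\[
|V(x)|/c\leq Cc^{-1/2}\scal{mcx}^{-1/2}.
\]
If $c$ is large, then $Cc^{-1/2}\leq\delta mc$, and Theorem \ref{theorem absence} applies with mass $mc$.
\end{proof}

\end{document}
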